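\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\Xr}{X_{reg}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\re}{\mathrm{Re}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf\large BERGMAN KERNELS OF K\"AHLER-EINSTEIN CURRENTS}
\bigskip
\centerline{\small THE PARTIAL $C^0$-ESTIMATE WITH SHARP CONSTANTS}
\bigskip\bigskip

{\noindent\small A{\scriptsize BSTRACT}. We prove that the normalized Bergman kernel of a polarized K\"ahler-Einstein current on a log terminal variety converges at every point, singular or not, to the reciprocal of the volume density. On non-collapsed families, the Bergman kernel and the volume ratio of geodesic balls are almost reciprocal at all but boundedly many scales. In particular, the sharp partial $C^0$-estimate conjectured by Donaldson and Sun, which is false for individual powers of the line bundle, holds after averaging over powers.}

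{\footnotesize\tableofcontents}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Song \cite{S1,S2} showed that the K\"ahler-Einstein current on a smooth minimal model of general type defines a compact metric space. By constructing holomorphic sections on this space, he obtained an analytic proof of Kawamata's base point free theorem. The size of such sections is measured by the Bergman kernel, and the purpose of this paper is to compute its leading term at the singular points.

Let $X$ be a normal projective variety of dimension $n\geq 2$ with log terminal singularities, and let $L$ be an ample line bundle on $X$. Let $h$ be a hermitian metric on $L$ with bounded local weights, which is smooth on $\Xr$ with K\"ahler curvature form $\omega$. Thus $\omega=\ddbar u$ if $e$ is a local frame and $|e|^2=e^{-u}$. We write $g$, $d$ and $\mu=\omega^n/n!$ for the Riemannian metric, the distance and the measure, and we put
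$$\rho_k(x)=\sup_{0\neq s\in H^0(X,L^k)}\frac{|s(x)|^2_{h^k}}{k^n\int_X|s|^2_{h^k}\,d\mu},\qquad
\theta(x,r)=\frac{\mu(B(x,r))}{\pi^nr^{2n}/n!}.$$
The volume density at $x$ is $\Theta(x)=\lim_{r\to0}\theta(x,r)$. By a K\"ahler-Einstein current we mean such an $\omega$ with $Ric(\omega)=\lambda\omega$ for some $\lambda\in\mathbb{R}$, in the sense of \cite{EGZ}.

On a smooth manifold $\rho_k\to(2\pi)^{-n}$, by the work of Tian \cite{T}. At an orbifold point the limit is multiplied by the order of the local group \cite{DLM}. For general log terminal singularities no local model for the metric is available. What is known is the partial $C^0$-estimate, which bounds $\rho_k$ from above and below along the multiples of a fixed integer. It is due to Donaldson-Sun \cite{DS} and Liu-Sz\'ekelyhidi \cite{LS} for manifolds, and to Sz\'ekelyhidi \cite{Sz} and Guo-Song-Sturm \cite{GSS} for singular spaces. Our first result identifies the limit.

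\begin{theorem}\label{main1}
Let $\omega$ be a K\"ahler-Einstein current as above. Then for every $x\in X$,
$$\lim_{k\to\infty}\rho_k(x)=\frac{1}{(2\pi)^n\,\Theta(x)}.$$
\end{theorem}

The limit is taken over all integers $k$. The theorem applies to the canonical models and the Calabi-Yau varieties of \cite{S2}. The density equals one exactly at the metric regular points, and these are the points of $\Xr$ by \cite{GSS}. Hence we have the following corollary.

\begin{corollary}
For a K\"ahler-Einstein current, $\lim_{k\to\infty}\rho_k(x)\geq(2\pi)^{-n}$ at every point, with equality if and only if $x$ is a smooth point of $X$.
\end{corollary}

Our second result is uniform in $X$, and it has content already for smooth manifolds.

\begin{definition}
Let $\cK=\cK(n,D,v)$ be the set of triples $(X,L,h)$ as above with $\mathrm{diam}(X,d)\leq D$ and $\mu(X)\geq v$ that satisfy one of the following conditions.
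\begin{enumerate}
\item $X$ and $h$ are smooth, and $Ric(\omega)\geq-\omega$.
\item $-\omega\leq Ric(\omega)\leq\omega$ on $\Xr$, and for some $p>1$ the measure $\omega^n$ has $L^p$ density with respect to a smooth adapted volume measure.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main2}
There exists $m=m(n,D,v)\in\mathbb{Z}^+$ with the following property. For any $\epsilon>0$ there exists $N=N(n,D,v,\epsilon)$ such that for all $(X,L,h)\in\cK$ and all $x\in X$,
$$\left|(2\pi)^n\,\theta(x,k^{-1/2})\,\rho_k(x)-1\right|\leq\epsilon$$
for every $k\in m\mathbb{Z}^+$ outside a union of $N$ intervals of the form $[a,2a]$.
\end{theorem}

The intervals depend on $X$ and $x$, but $m$ does not depend on $\epsilon$. Donaldson and Sun \cite{DS} conjectured that, for suitable powers $k$ independent of $X$ and $x$, the Bergman kernel lies almost between $(2\pi)^{-n}$ and $(2\pi)^{-n}c^{-1}$, where $c$ is the non-collapsing constant. This was disproved by Zhou \cite{Z}. The next corollary shows that these bounds are correct on average.

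\begin{corollary}\label{average}
For any $\epsilon>0$ there exists $J_0=J_0(n,D,v,\epsilon)$ such that for all $J\geq J_0$, $(X,L,h)\in\cK$ and $x\in X$,
$$\frac{1-\epsilon}{(2\pi)^n}\leq\frac1J\sum_{j=1}^J\rho_{2^jm}(x)\leq\frac{1+\epsilon}{(2\pi)^n\,c(x)},\qquad c(x)=\inf_{0<r\leq1}\theta(x,r).$$
\end{corollary}

Both theorems rest on a normal form for the hermitian metric (Theorem \ref{normal}). At any scale where the geometry is almost conical, $L^m$ has a holomorphic frame whose norm is almost the Gaussian $e^{-md(x,\cdot)^2/4}$. The use of Gaussian sections on cones is due to Donaldson-Sun. The closest earlier statement is \cite[Proposition 3.1]{LS}, which produces such a section on a smooth manifold for \emph{some} power of $L$, bounded in terms of the desired accuracy. Potentials close to the squared distance are also used in \cite{HS,CS}. For Theorem \ref{main1} we need \emph{every} large power, and we need it on singular spaces.

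Our proof starts from the partial $C^0$-estimate. Comparing consecutive scales gives local potentials of quadratic size, all in the same holomorphic gauge. We then remove their low order terms by using the radial vector field of the limiting cone. The argument requires neither uniqueness of tangent cones nor any smooth or holomorphic structure on them.

These results are asymptotic, and they fall short of the effective form of the embedding theorem. In particular, we do not settle Fujita's very ampleness conjecture; see Section \ref{discuss}.

\section{A priori estimates for holomorphic sections}

In Sections 2--5 we assume that $(X,L,h)\in\cK$. Constants $C,c$ depend only on $n,D,v$ unless we say otherwise, and $\Delta$ is the Laplace-Beltrami operator. A local potential $u$ of $\omega$ satisfies $\Delta u=2n$.

We will use the following known results.

\begin{theorem}\label{known}
Let $(X,L,h)\in\cK$.
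\begin{enumerate}
\item The metric completion of $(\Xr,g,\mu)$ is a compact non-collapsed $RCD(-1,2n)$ space homeomorphic to $X$. Its regular set is $\Xr$.
\item There are $\chi_j\in C_c^\infty(\Xr)$ with $0\leq\chi_j\leq1$, equal to $1$ on an exhausting sequence of compact sets, such that $\int|\nabla\chi_j|^2d\mu\to0$.
\item There exist $m\geq2$ and $b>0$, depending only on $n,D,v$, such that $\rho_k\geq b$ on $X$ for all $k\in m\mathbb{Z}^+$.
\end{enumerate}
\end{theorem}

In case (2) of the definition of $\cK$, these statements are \cite[Theorem 1.1, Corollary 1.1, Section 2.2, Theorem 1.4]{GSS}. In case (1) only the last statement is an issue. It follows from \cite[Proposition 3.1]{LS}, applied to $L^{kl}$ for a bounded $l$ chosen so that the geometry at the given point is almost conical, on raising the resulting section to a bounded power. We fix $m$ and $b$ from now on.

Let $\bar\theta(x,r)$ be the ratio of $\mu(B(x,r))$ to the volume of an $r$-ball in the simply connected $2n$-dimensional space form with $Ric=-g$. By volume comparison, $\bar\theta$ is non-increasing in $r$, and there exists $\kappa=\kappa(n,D,v)>0$ such that
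\begin{equation}\label{noncol}
\kappa\leq\bar\theta(x,r)\leq1,\qquad 0<r\leq1.
\end{equation}
Also $\bar\theta/\theta\to1$ uniformly as $r\to0$.

We use the standard elliptic theory on $RCD$ spaces, namely the local Sobolev inequality, Moser iteration and the gradient estimate \cite{J}. The gradient estimate says that a weak solution of $\Delta f=a$ on $B(x,r)$, with $a$ constant and $r\leq1$, satisfies
\begin{equation}\label{grad}
\sup_{B(x,r/2)}|\nabla f|\leq C\Big(r^{-1}\sup_{B(x,r)}|f|+|a|r\Big).
\end{equation}
The next lemma allows us to compute on $\Xr$.

\begin{lemma}\label{remove}
Let $U\subset X$ be open. Let $w$ be locally Lipschitz on $U\cap\Xr$ and locally bounded on $U$. Suppose that $\Delta w\geq\phi$ on $U\cap\Xr$, where $\phi$ is locally bounded from below on $U$. Then $w\in W^{1,2}_{loc}(U)$ and $\Delta w\geq\phi$ weakly on $U$.
\end{lemma}

\begin{proof}
Let $\eta\geq0$ be Lipschitz with compact support in $U$. We can assume that $w\geq0$ near this support. Testing the inequality against $\chi_j^2\eta^2w$ bounds $\int\chi_j^2\eta^2|\nabla w|^2$ uniformly in $j$, and so $w\in W^{1,2}_{loc}$. We then test against $\chi_j\eta$. The term containing $\nabla\chi_j$ tends to $0$, and the conclusion follows from Fatou's lemma.
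\end{proof}

Since $X$ is normal, a holomorphic function on $U\cap\Xr$ extends to $U$. By Lemma \ref{remove} and (\ref{grad}) it is harmonic and locally Lipschitz on $U$. In the same way, the local potentials of $\omega$ are locally Lipschitz.

In the next two lemmas, $E$ is any hermitian holomorphic line bundle on $X$ with bounded local weights and curvature $k\omega$, where $k\geq2$ is real. All balls and norms are taken with respect to $kg$.

\begin{lemma}\label{moser}
If $s$ is a holomorphic section of $E$ on $B(y,2)$, then
$$\sup_{B(y,1)}\left(|s|+|\nabla s|\right)\leq C\|s\|_{L^2(B(y,2))}.$$
\end{lemma}

\begin{proof}
In a local frame we have $s=fe$ and $\nabla s=(\partial f-f\partial\varphi)e$, where $\varphi$ is the local weight. Hence $|s|$ and $|\nabla s|$ are locally bounded on $B(y,2)$. On $\Xr$, the Bochner formulas (see \cite[Proposition 2.1]{DS}) give
$$\Delta|s|^2=2|\nabla s|^2-2n|s|^2,\qquad\Delta|s|\geq-C|s|,\qquad\Delta|\nabla s|\geq-C|\nabla s|.$$
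By Lemma \ref{remove} these hold weakly across the singular set. The first formula controls $\nabla s$ in $L^2(B(y,3/2))$. The lemma then follows from Moser iteration and (\ref{noncol}).
\end{proof}

\begin{lemma}\label{hor}
Let $P$ be the orthogonal projection of $L^2(X,E)$ onto $H^0(X,E)$. If $\sigma$ and $\dbar\sigma$ are square integrable on $\Xr$, then
$$\|\sigma-P\sigma\|_{L^2}\leq C\|\dbar\sigma\|_{L^2}.$$
\end{lemma}

\begin{proof}
The manifold $\Xr$ carries a complete K\"ahler metric. The curvature of $E\otimes K_X^{-1}$ on $\Xr$ is $k\omega+Ric(\omega)\geq k\omega/2$. By Demailly's theorem \cite[Theorems 1.5 and 4.1]{D}, we can solve $\dbar w=\dbar\sigma$ with $\|w\|\leq C\|\dbar\sigma\|$. The section $\sigma-w$ is holomorphic and extends to $X$ by normality.
\end{proof}

For $k\in m\mathbb{Z}^+$ and $y\in X$, let $S_{k,y}\in H^0(X,L^k)$ be a section of norm one with $|S_{k,y}(y)|^2=\rho_k(y)$. It is orthogonal to all sections vanishing at $y$.

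\begin{lemma}\label{decay}
If $R\geq4$ and $\sqrt k\,d(y,z)\geq R+2$, then $|S_{k,y}(z)|\leq CR^{-1/2}$.
\end{lemma}

\begin{proof}
We work with the metric $kg$ and write $S=S_{k,y}$. Choose a function $0\leq\eta\leq1$ which vanishes on $B(y,2)$, equals $1$ outside $B(y,R)$, and satisfies $|\nabla\eta|\leq2/R$. By Lemma \ref{hor},
$$\|\eta S-P(\eta S)\|\leq C/R.$$
Since $\eta S=0$ on $B(y,2)$, Lemma \ref{moser} gives $|P(\eta S)(y)|\leq C/R$. Therefore
$$\int\eta|S|^2=\langle P(\eta S),S\rangle=\frac{|P(\eta S)(y)|}{\rho_k(y)^{1/2}}\leq\frac CR.$$
We now apply Lemma \ref{moser} on $B(z,2)$.
\end{proof}

\section{Local potentials and $L^2$-estimates}

We fix $x\in X$ and return to the metric $g$. For $j\geq0$, let $k_j=4^jm$, and let $s_j$ be the multiple of $S_{k_j,x}$ with $|s_j(x)|=1$. By Theorem \ref{known}(3) and Lemma \ref{moser},
$$|s_j|\leq C,\qquad|\nabla s_j|\leq C2^j.$$
Hence there exists $r_0=r_0(n,D,v)\in(0,1)$ such that on $B_j=B(x,2^{-j}r_0)$,
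\begin{equation}\label{frame}
\tfrac12\leq|s_j|\leq2,\qquad\tfrac12\leq|s_{j+1}|\leq2.
\end{equation}
The function $u_0=-m^{-1}\log|s_0|^2$ is a potential for $\omega$ on $B_0$.

\begin{definition}
A potential $u$ for $\omega$ on an open set $U\subset B_0$ is \emph{admissible} if $u=u_0-\re F$ for a single-valued holomorphic function $F$ on $U$.
\end{definition}

Admissibility is what allows us to pass from one power of $L$ to another. If $u=u_0-\re F$, then for every $k\in m\mathbb{Z}^+$,
\begin{equation}\label{allpowers}
e=s_0^{k/m}\exp(kF/2)\quad\text{is a frame of }L^k\text{ on }U,\qquad|e|^2=e^{-ku}.
\end{equation}

\begin{lemma}\label{quadratic}
After decreasing $r_0$, for every $r\leq r_0$ there exists an admissible potential $u$ on $B(x,r)$ with $|u|\leq Cr^2$.
\end{lemma}

\begin{proof}
The quotient $q_j=s_{j+1}/s_j^4$ is a holomorphic function on $B_j$, with $|q_j(x)|=1$ and $|\nabla q_j|\leq C2^j$. After decreasing $r_0$ by a uniform factor, we have $|q_j/q_j(x)-1|\leq1/2$ on $B_j$. Hence $q_j$ has a holomorphic logarithm on $B_j$. On this ball,
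$$s_j=s_0^{4^j}\prod_{i<j}q_i^{4^{j-1-i}}=s_0^{4^j}\exp(G_j)$$
with $G_j$ holomorphic. Therefore
$$u_j=-k_j^{-1}\log|s_j|^2=u_0-2k_j^{-1}\re G_j$$
is admissible, and $|u_j|\leq C4^{-j}$ by (\ref{frame}). We take the largest $j$ with $r\leq2^{-j}r_0$.
\end{proof}

Geodesic balls need not be pseudoconvex, so the following local estimate requires an argument.

\begin{proposition}\label{localdbar}
There exists $\tau=\tau(n,D,v)\in(0,1/2)$ with the following property. Let $r\leq r_0$, and let $G$ be a smooth function on $B(x,r)\cap\Xr$ such that $G$ and $\dbar G$ are square integrable. Then there exists a holomorphic function $F$ on $B(x,\tau r)$ with
$$\|G-F\|_{L^2(B(x,\tau r))}\leq Cr\,\|\dbar G\|_{L^2(B(x,r))}.$$
\end{proposition}

\begin{proof}
Take the largest $j$ with $r\leq2^{-j}r_0$. Let $k=Tk_j$, where $T$ is a large integer. For $y$ with $d(x,y)=r/2$, we put
$$t_y=S_{k,y}-\frac{S_{k,y}(x)}{S_{k,x}(x)}\,S_{k,x}.$$
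Then $t_y(x)=0$. Since $\sqrt k\,d(x,y)\geq c\sqrt T$, Lemma \ref{decay} allows us to fix $T=T(n,D,v)$ so that $|t_y(y)|\geq\sqrt b/2$. By (\ref{frame}) and Lemma \ref{moser}, the holomorphic function $f_y=t_y/s_j^T$ on $B(x,r)$ satisfies
$$f_y(x)=0,\qquad|f_y(y)|\geq c,\qquad|\nabla f_y|\leq C/r.$$

By the doubling property, we can choose a bounded number of points $y$ so that $\psi=\sum|f_y|^2$ satisfies $\psi\geq2c_0$ on $\{d(x,\cdot)=r/2\}$, for a uniform $c_0>0$. We also have $\psi\leq Cr^{-2}d(x,\cdot)^2$. Hence
$$\Omega=B(x,r/2)\cap\{\psi<c_0\}$$
contains $B(x,\tau r)$ for a uniform $\tau>0$, and $\psi=c_0$ on $\partial\Omega$. Adding $-\ddbar\log(c_0-\psi)$ to a complete K\"ahler form on $\Xr$, we obtain a complete K\"ahler form on $\Omega\cap\Xr$.

Let $u$ be the potential given by Lemma \ref{quadratic}. The weight $2r^{-2}u$ is uniformly bounded, and
$$\ddbar(2r^{-2}u)+Ric(\omega)\geq r^{-2}\omega.$$
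By \cite[Theorem 4.1]{D}, we can solve $\dbar w=\dbar G$ on $\Omega\cap\Xr$ with $\|w\|_{L^2}\leq Cr\|\dbar G\|_{L^2}$. We take $F=G-w$.
\end{proof}

\section{Riemannian geometric limits}\label{limits}

\begin{definition}
For $\delta\in(0,1)$, we say that $r>0$ is a \emph{$\delta$-conical scale} at $x$ if
$$r\leq\delta^2\qquad\text{and}\qquad\log\bar\theta(x,\delta r)-\log\bar\theta(x,r/\delta)\leq\delta.$$
\end{definition}

In this section we consider $(X_i,L_i,h_i)\in\cK$, points $x_i\in X_i$, and $\delta_i$-conical scales $r_i$ at $x_i$, where $\delta_i\to0$. We equip $X_i$ with the rescaled metric $r_i^{-2}g_i$ and the rescaled K\"ahler form. We write $d_i$ for the distance from $x_i$, and $B_i(R)=\{d_i<R\}$.

After passing to a subsequence, $(X_i,x_i)$ converges in the pointed measured Gromov-Hausdorff sense to a non-collapsed $RCD(0,2n)$ space $(V,o)$. All balls centered at $o$ have the same volume ratio
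$$\vartheta=\lim_{i\to\infty}\theta(x_i,r_i)\geq\kappa.$$
By \cite{DG1,DG2,K}, $V$ is the metric cone with vertex $o$ over a compact $RCD(2n-2,2n-1)$ space $Y$. Let $\varrho$ be the distance from $o$, let $B(R)=\{\varrho<R\}$, and let $\xi=\varrho\,\partial_\varrho$.

Separating variables, we can write any harmonic function on $B(R)$ as
\begin{equation}\label{expand}
f=\sum_\lambda\varrho^\lambda f_\lambda.
\end{equation}
Here $f_\lambda$ is an eigenfunction on $Y$ with eigenvalue $\lambda(\lambda+2n-2)$. The exponents $\lambda\geq0$ form a discrete set, and $f_0$ is the constant $f(o)$. The function $\xi f=\sum\lambda\varrho^\lambda f_\lambda$ is again harmonic.

We will use the following stability property \cite[Theorem 4.4]{AH}. Suppose that $\Delta f_i=a$ on $B_i(R)$ for a constant $a$, and that the $f_i$ are locally uniformly bounded. Then a subsequence converges locally uniformly, and strongly in $W^{1,2}_{loc}$, to a solution of $\Delta f=a$ on $B(R)$.

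The next lemma is the almost cone estimate of Cheeger-Colding \cite{CC}. We recall its proof in our setting.

\begin{lemma}\label{radial}
For any $R>0$ there exist functions $b_i$ on $B_i(R)$ with $\Delta b_i=2n$ such that $b_i\to\varrho^2/2$ locally uniformly and, for all $R'<R$,
$$\int_{B_i(R')}|\nabla^2b_i-g|^2\,d\mu\to0.$$
\end{lemma}

\begin{proof}
Let $q_i=d_i^2/2$. The Laplacian comparison theorem \cite{G} gives $\Delta q_i\leq(2n+o(1))\mu$ on bounded sets, in the sense of measures. For a smooth cut-off function $\phi$ on $[0,\infty)$, we have
$$\int\phi(d_i)\,(2n\mu-\Delta q_i)=\int\left(2n\phi(d_i)+d_i\phi'(d_i)\right)d\mu\to0,$$
since the corresponding integral on the cone vanishes. Hence the total variation of $2n\mu-\Delta q_i$ on $B_i(R)$ tends to $0$.

Let $b_i$ solve $\Delta b_i=2n$ with $b_i-q_i\in W^{1,2}_0(B_i(R))$. These functions are uniformly bounded by the maximum principle and Moser iteration. Integrating by parts, we obtain $\int|\nabla(b_i-q_i)|^2\to0$. Together with (\ref{grad}), this gives the locally uniform convergence. It also shows that
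$$w_i=\tfrac12|\nabla b_i|^2-b_i\to0\quad\text{in }L^1_{loc}.$$

On the regular part, the Bochner formula gives
$$\Delta w_i\geq|\nabla^2b_i-g|^2-r_i^2|\nabla b_i|^2.$$
This holds weakly on $B_i(R)$ by Lemma \ref{remove}. We test it against a cut-off function with uniformly bounded gradient and Laplacian \cite[Lemma 3.1]{MN}.
\end{proof}

We do not use a complex structure on $V$. The following notion takes the place of pluriharmonic functions.

\begin{definition}
A function $f$ on $B(R)$ belongs to $\mathcal{P}(R)$ if it is the locally uniform limit of real harmonic functions $f_i$ on $B_i(R)$ such that $\int_{B_i(R')}|\partial\dbar f_i|^2\to0$ for all $R'<R$.
\end{definition}

\begin{proposition}\label{euler}
If $f\in\mathcal{P}(R)$, then there exist holomorphic functions $F_i$ on $B_i(\tau R/2)$ such that $\re F_i\to\xi f$ locally uniformly. In particular, $\xi f\in\mathcal{P}(\tau R/2)$.
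\end{proposition}

\begin{proof}
Let $J$ be the complex structure, and let $b_i$ be given by Lemma \ref{radial}. We consider
$$G_i=2\,\partial f_i(\nabla b_i)=\langle\nabla f_i,\nabla b_i\rangle-\sqrt{-1}\,\langle\nabla f_i,J\nabla b_i\rangle.$$
In holomorphic coordinates, $G_i$ is a constant multiple of $g^{p\bar q}\,\partial_pf_i\,\partial_{\bar q}b_i$. Hence $\dbar G_i$ involves only the $(1,1)$-part of $\nabla^2f_i$ and the $(0,2)$-part of $\nabla^2b_i$. The metric $g$ has no $(0,2)$-part, and so
$$|\dbar G_i|\leq C\left(|\partial\dbar f_i|\,|\nabla b_i|+|\nabla f_i|\,|\nabla^2b_i-g|\right).$$
By (\ref{grad}), the gradients of $f_i$ and $b_i$ are uniformly bounded on $B_i(R/2)$. Therefore $G_i$ is uniformly bounded and $\dbar G_i\to0$ in $L^2$ on this ball.

Proposition \ref{localdbar} now gives holomorphic functions $F_i$ on $B_i(\tau R/2)$ with $\|F_i-G_i\|_{L^2}\to0$. By the strong $W^{1,2}_{loc}$ convergence of $f_i$ and $b_i$,
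$$\re G_i=\langle\nabla f_i,\nabla b_i\rangle\to\langle\nabla f,\nabla(\varrho^2/2)\rangle=\xi f$$
in $L^2_{loc}$. The functions $\re F_i$ are harmonic and bounded in $L^2$. They are therefore locally uniformly Lipschitz, and they converge to $\xi f$ locally uniformly.
\end{proof}

\section{Local normal form for the hermitian metric}

The following is the main estimate of the paper.

\begin{theorem}\label{normal}
For any $\epsilon>0$ and $R\geq1$ there exists $\delta=\delta(n,D,v,\epsilon,R)>0$ with the following property. If $(X,L,h)\in\cK$ and $r$ is a $\delta$-conical scale at $x\in X$, then there exists an admissible potential $u$ on $B(x,Rr)$ such that
$$\left|u-\tfrac12d(x,\cdot)^2\right|\leq\epsilon r^2.$$
\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence as in Section \ref{limits}, converging to a cone $V$, for which the conclusion fails for all $i$. We rescale the potentials by $r_i^{-2}$.

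The expansion (\ref{expand}) has only finitely many exponents in $(0,3)$. Choose a real polynomial $Q$ such that $Q(0)=0$ and $Q(\lambda)=1$ for each of these exponents. Let $p$ be a positive integer with $p\geq\deg Q$, and let $\tau_1=(\tau/2)^p$. We write $C_V$ for constants which may also depend on $V$ and $Q$. They will not depend on the number $S>8R/\tau_1$, which we choose at the end.

For large $i$, Lemma \ref{quadratic} gives admissible potentials $u_i$ on $B_i(S)$ with $|u_i|\leq CS^2$. Let $b_i$ be given by Lemma \ref{radial} on $B_i(S)$, and put $f_i=u_i-b_i$. Then $f_i$ is harmonic. Since $\ddbar u_i$ is the K\"ahler form, we have
$$|\partial\dbar f_i|\leq C|\nabla^2b_i-g|.$$
After passing to a subsequence, $f_i$ converges to some $f\in\mathcal{P}(S)$ with $|f|\leq CS^2$.

We apply Proposition \ref{euler} $p$ times. Each of $\xi f,\dots,\xi^pf$ is then a limit of real parts of holomorphic functions on $B_i(\tau_1S)$. Since $Q$ has no constant term, there are holomorphic functions $F_i$ on $B_i(\tau_1S)$ with
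$$\re F_i\to f(o)+Q(\xi)f$$
locally uniformly.

Consider the harmonic function
$$\tilde f=f-f(o)-Q(\xi)f=\sum_{\lambda\geq3}(1-Q(\lambda))\,\varrho^\lambda f_\lambda.$$
Applying the gradient estimate on $V$ successively to $f,\xi f,\dots,\xi^{p-1}f$, we have $|\tilde f|\leq C_VS^2$ on $B(S/2)$. The terms of the expansion are orthogonal on every sphere, and all of them have degree at least $3$. Hence
$$\frac{1}{\mu(B(4R))}\int_{B(4R)}\tilde f^2\leq\Big(\frac{8R}{S}\Big)^6\frac{1}{\mu(B(S/2))}\int_{B(S/2)}\tilde f^2\leq C_V\frac{R^6}{S^2}.$$
The mean value inequality now gives $|\tilde f|\leq C_VR^3/S$ on $B(2R)$.

We choose $S$ so that $C_VR^3/S<\epsilon/2$. The potentials $u_i-\re F_i$ are admissible, and
$$u_i-\re F_i-\tfrac12d_i^2=(f_i-\re F_i)+\left(b_i-\tfrac12d_i^2\right)\to\tilde f$$
uniformly on $B_i(R)$. Thus the conclusion holds for large $i$ in our subsequence. This is a contradiction.
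\end{proof}

\section{Global sections}

We now compute the Bergman kernel from the normal form. For a hermitian line bundle $E$ with curvature $k\omega$, let $\rho_E$ be its Bergman kernel with respect to the measure $(k\omega)^n/n!$. Thus $\rho_{L^k}=\rho_k$.

\begin{proposition}\label{gauss}
Consider a sequence as in Section \ref{limits}. Let $E_i$ be hermitian line bundles on $X_i$ with bounded local weights and curvature $r_i^{-2}\omega_i$. Suppose that for every $R$ there exist, for large $i$, holomorphic frames $e_i$ of $E_i$ on $B_i(R)$ such that
$$\sup_{B_i(R)}\left|\log|e_i|^2+\tfrac12d_i^2\right|\to0.$$
Then $\rho_{E_i}(x_i)\to\left((2\pi)^n\vartheta\right)^{-1}$.
\end{proposition}

\begin{proof}
Since $\mu(B(R))=\vartheta\pi^nR^{2n}/n!$ for all $R$, we have
\begin{equation}\label{mass}
\int_Ve^{-\varrho^2/2}\,d\mu=(2\pi)^n\vartheta.
\end{equation}

We first prove the upper bound. Pass to a subsequence along which $\rho_{E_i}(x_i)$ tends to its upper limit $\bar\rho$. Let $s_i$ be sections of norm one with $|s_i(x_i)|^2=\rho_{E_i}(x_i)$, and write $s_i=f_ie_i$ on $B_i(R)$. The holomorphic functions $f_i$ are bounded in $L^2(B_i(R))$. A subsequence therefore converges locally uniformly to a complex valued harmonic function $f$ on $B(R)$, with
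$$|f(o)|^2=\bar\rho,\qquad\int_{B(R)}|f|^2e^{-\varrho^2/2}\,d\mu\leq1.$$
By (\ref{expand}), the average of $|f|^2$ over each sphere centered at $o$ is at least $|f(o)|^2$. Hence $\bar\rho\int_{B(R)}e^{-\varrho^2/2}\leq1$. Letting $R\to\infty$ and using (\ref{mass}), we obtain $\bar\rho\leq((2\pi)^n\vartheta)^{-1}$.

For the lower bound, let $R>4$. Choose a function $0\leq\chi\leq1$ which equals $1$ on $[0,R-2]$, vanishes on $[R-1,\infty)$, and satisfies $|\chi'|\leq2$. The section $\sigma_i=\chi(d_i)e_i$ extends by zero to $X_i$. We have $|\sigma_i(x_i)|\to1$, and
$$\limsup_i\|\sigma_i\|^2\leq(2\pi)^n\vartheta,\qquad\limsup_i\|\dbar\sigma_i\|^2\leq\epsilon_R^2:=CR^{2n}e^{-(R-2)^2/2}.$$
The difference $\sigma_i-P\sigma_i$ is holomorphic on $B_i(2)$. By Lemmas \ref{moser} and \ref{hor}, its norm at $x_i$ is at most $C\|\dbar\sigma_i\|$. Since $\|P\sigma_i\|\leq\|\sigma_i\|$, it follows that for large $R$,
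$$\liminf_i\rho_{E_i}(x_i)\geq\frac{(1-C\epsilon_R)^2}{(2\pi)^n\vartheta}.$$
We let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We claim that for any $\epsilon>0$ there exists $\delta=\delta(n,D,v,\epsilon)>0$ such that the estimate holds whenever $k\in m\mathbb{Z}^+$ and $k^{-1/2}$ is a $\delta$-conical scale at $x$. Otherwise, we obtain a sequence as in Section \ref{limits}, with $r_i=k_i^{-1/2}$, along which the estimate fails. By Theorem \ref{normal} and (\ref{allpowers}), the bundles $L_i^{k_i}$ satisfy the hypothesis of Proposition \ref{gauss}. Since $\theta(x_i,r_i)\to\vartheta$, this is a contradiction.

It remains to count the scales that are not $\delta$-conical. The scales $k^{-1/2}>\delta^2$ correspond to $k<\delta^{-4}$. Among the other non-conical scales $r$, choose a maximal collection for which the intervals $(\delta r,r/\delta)$ are disjoint. The monotone function $\log\bar\theta(x,\cdot)$ drops by more than $\delta$ on each of these intervals. By (\ref{noncol}), there are at most $\delta^{-1}|\log\kappa|$ of them. By maximality, every non-conical scale $r\leq\delta^2$ is within a factor $\delta^{-2}$ of a chosen one. Hence the exceptional $k$ are covered by a number of intervals $[a,2a]$ which depends only on $\delta$ and $\kappa$.
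\end{proof}

\begin{proof}[Proof of Corollary \ref{average}]
Each interval $[a,2a]$ contains at most two of the numbers $2^jm$. By Lemma \ref{moser}, $\rho_k\leq C$. By (\ref{noncol}), $\theta(x,r)$ is uniformly bounded from above and below for $r\leq1$, and $\theta(x,r)\leq1+o(1)$ uniformly as $r\to0$. Thus, apart from a bounded number of indices $j$, Theorem \ref{main2} gives
$$1-\frac\epsilon2\leq(2\pi)^n\rho_{2^jm}(x)\leq\frac{1+\epsilon/2}{c(x)}.$$
The remaining indices contribute $O(1/J)$ to the average.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose an integer $l\geq\max(1,|\lambda|)$. The density of $\omega^n$ with respect to an adapted measure is bounded, and the diameter is finite by \cite{GSS}. Hence $(X,L^l,h^l)$ belongs to some $\cK(n,D,v)$. The volume ratio at $x$ has a positive limit as $r\to0$. Therefore, for each $\delta$, all sufficiently small scales are $\delta$-conical at $x$.

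Let $s_0\in H^0(X,L^{lm})$ be the section used in Section 3 to define admissible potentials for $l\omega$. Choose a frame $e_0$ of $L$ near $x$. On a fixed smaller neighborhood of $x$, we can write $s_0=e_0^{lm}\exp(G)$ with $G$ holomorphic. Hence every admissible potential on a small ball centered at $x$ has the form $-l\log|e|^2$ for a holomorphic frame $e$ of $L$ itself.

By Theorem \ref{normal}, for each $R$ and all large $k$ there is a frame $e_k$ of $L$ on the $g$-ball $B(x,Rk^{-1/2})$ such that
$$\sup_{B(x,Rk^{-1/2})}\left|\log|e_k^{\otimes k}|^2+\tfrac k2d(x,\cdot)^2\right|\to0.$$
Now take any sequence $k_i\to\infty$, and put $r_i=(l/k_i)^{1/2}$ and $E_i=L^{k_i}$. A subsequence is as in Section \ref{limits} for the metric $l\omega$, with $\vartheta=\Theta(x)$. Proposition \ref{gauss} gives $\rho_{k_i}(x)\to((2\pi)^n\Theta(x))^{-1}$ along this subsequence. Since the sequence was arbitrary, the theorem follows.
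\end{proof}

\section{Generalizations and discussions}\label{discuss}

\noindent{\it 7.1. Canonical models of arbitrary varieties of general type.} Let $L$ be an ample $\mathbb{Q}$-Cartier Weil divisor which is Cartier near $x$. We define $\rho_k$ by using the square integrable sections of $L^k$ on $\Xr$. Theorem \ref{normal} applies to a Cartier multiple of $L$. The proof of Lemma \ref{hor} takes place on $\Xr$, and Proposition \ref{gauss} uses Lemma \ref{moser} only near $x$. Hence the proof of Theorem \ref{main1} applies without change. In particular, we have the following.

\begin{corollary}
Let $X$ be the canonical model of a projective manifold of general type, with its K\"ahler-Einstein current. Let $r$ be the Cartier index of $K_X$ at $x$. Then the Bergman kernels of the powers of $K_X$ satisfy
$$\lim_{k\to\infty}\rho_{rk}(x)=\frac{1}{(2\pi)^n\Theta(x)}.$$
\end{corollary}

\medskip
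\noindent{\it 7.2. Small geodesic balls are almost Stein.} The normal form also improves the domain $\Omega$ of Proposition \ref{localdbar}.

\begin{corollary}
Let $\omega$ be a K\"ahler-Einstein current, let $x\in X$, and let $\epsilon\in(0,1)$. For all sufficiently small $r$ there is a Stein open set $\Omega$ with $B(x,(1-\epsilon)r)\subset\Omega\subset B(x,r)$.
\end{corollary}

\begin{proof}
By Theorem \ref{normal}, there is a potential $u$ on $B(x,r)$ with $|u-d(x,\cdot)^2/2|\leq\epsilon r^2/8$. Put $a=(1/2-\epsilon/4)r^2$ and $\Omega=\{u<a\}$. This set contains $B(x,(1-\epsilon)r)$ and is relatively compact in $B(x,r)$. If $z$ is an embedding of an affine neighborhood of $x$, then $|z|^2-\log(a-u)$ is a continuous strictly plurisubharmonic exhaustion of $\Omega$. Hence $\Omega$ is Stein by Narasimhan's theorem \cite{N}.
\end{proof}

\medskip
\noindent{\it 7.3. Effective questions.} We obtain no rate of convergence in Theorem \ref{main1}, and the integers $m$ and $N$ in Theorem \ref{main2} come from compactness arguments. A proof of Fujita's freeness conjecture has recently been announced in \cite{O}. The corresponding question for embeddings is whether $K_X+mL$ is very ample for some $m$ depending only on the dimension. Our estimates depend on the non-collapsing constant, and they do not answer this question.

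\end{document}
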